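\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}

\newcommand{\bg}{\bar g}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\SSS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{extthm}{Theorem}
\renewcommand{\theextthm}{\Alph{extthm}}

\begin{document}

\begin{abstract}
We consider the Einstein equations coupled to a massless scalar field in spherical symmetry, for large asymptotically flat data on an outgoing light cone with a regular vertex.

We show that a solution which remains regular for a long enough time is global and disperses. This rules out the blow-up at infinity left open by Luk and Oh. We also show that every solution on the boundary of the set of dispersing solutions forms a naked singularity. In particular, every nonzero smooth compactly supported profile has a multiple that forms one.

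The main tool is a quantitative, scale-invariant form of the rigidity of nonradiative solutions, the principle behind the work of Duyckaerts and Roy on radial wave systems.
\end{abstract}

\title[Dispersion and threshold of collapse]{Dispersion and the threshold of collapse for the spherically symmetric Einstein--scalar field system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and main results}

The subject of this article is the system $\mathrm{Ric}=2\,d\phi\otimes d\phi$, $\Box\phi=0$ for a real scalar field $\phi$ in a spherically symmetric spacetime of dimension $1+3$. Let $r$ be the area radius, and label each outgoing light cone by the proper time $u$ of its vertex on the central geodesic. The metric is then $-g\bg\,du^2-2g\,du\,dr+r^2d\sigma_{\mathbb S^2}$. Christodoulou \cite{Ch86} reduced the system to one equation for $h=\partial_r(r\phi)$:
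\begin{equation}\label{eq:E}
\left\{\begin{aligned}
Dh&=\frac{(g-\bg)(h-\phi)}{2r},\qquad D=\partial_u-\frac{\bg}{2}\partial_r,\\
h_{\restriction u=0}&=h_0\in X,
\end{aligned}\right.
\end{equation}
where, on each cone,
\[
\phi=\frac1r\int_0^rh\,d\rho,\qquad g=\exp\int_0^r(h-\phi)^2\frac{d\rho}{\rho},\qquad \bg=\frac1r\int_0^rg\,d\rho .
\]
We fix $a\in(\frac12,1)$. The space $X$ consists of the functions $h\in C^1([0,\infty))$ such that $h$ and $(1+r)^{1+a}h'$ tend to $0$ at infinity, with norm $\sup\,(1+r)^{1+a}|h'|$. Equation \eqref{eq:E} is locally well-posed in $X$ (Proposition \ref{P:LWP}). We write $[0,U)$ for the maximal interval of existence.

The Hawking mass $m$, the mass ratio $\mu$ and the Bondi time $t$ are given by
\[
\mu=\frac{2m}{r}=1-\frac{\bg}{g}\in[0,1),\qquad t(u)=\int_0^ug(u',\infty)\,du'\geq u .
\]
The Bondi time is the time measured by observers at infinity. The Bondi mass is $M(u)=m(u,\infty)$, and we set $M=M(0)$. Throughout, $\ell>0$ is any length such that
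\begin{equation}\label{ell}
M\leq\ell,\qquad |h_0'(r)|\leq \ell^ar^{-1-a}\quad\text{for }r\geq\ell .
\end{equation}
One can choose $\ell$ uniformly on bounded subsets of $X$. Apart from the mass, $\ell$ puts no restriction on $h_0$ in $[0,\ell]$.

If $h$ is a solution, so is $h(u/\lambda,r/\lambda)$. This scaling preserves $\mu$ and the total variation
\[
V(u)=\int_0^\infty|\partial_rh(u,r)|\,dr,
\]
and multiplies the mass by $\lambda$. The bound given by the mass is therefore supercritical.

We want to describe the global solutions, and the solutions that separate them from the others. We begin with what is known.

\subsection{Known results}

Christodoulou gave a criterion for the formation of trapped surfaces \cite{Ch91}, and showed that a positive final Bondi mass leads to a black hole \cite{Ch87}. He constructed naked singularities from data of finite regularity \cite{Ch94}, and proved that naked singularities are unstable in a class of rough data \cite{Ch99}. For black hole exteriors, decay was proved by Dafermos and Rodnianski \cite{DR05}. On the side of complete solutions, one has the following results, which we recall for comparison and do not use in the proofs.

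\begin{extthm}\label{T:known}
\leavevmode
\begin{enumerate}
\item[(i)] (\cite{Ch93}) If $V(0)$ is smaller than an absolute constant, the solution is global and future causally geodesically complete.
\item[(ii)] (\cite{LO15}) A future causally geodesically complete solution, with sufficiently regular and decaying data, either obeys sharp polynomial decay estimates or \emph{blows up at infinity}, in the sense that certain scale-invariant spacetime norms are infinite. The first case holds for the solutions in (i).
\end{enumerate}
\end{extthm}

Luk and Oh left open whether blow-up at infinity can occur. The mass gives no obvious obstruction, since a strong field at a scale $\lambda(u)\to0$ carries a mass that tends to $0$. Complete solutions with large total variation were constructed in \cite{LOY18}.

The boundary of the dispersive regime was explored numerically by Choptuik \cite{Chop93}; see also \cite{GMG07}. These computations led to the conjecture that a family of smooth data going from dispersion to a black hole passes through a naked singularity. Reiterer and Trubowitz \cite{RT19} gave a computer-assisted construction of Choptuik's self-similar solution near the past light cone of its singular point. Self-similar exterior regions were constructed in \cite{CK24}, and the stability of continuously self-similar naked singularities is studied in \cite{Zh26}. To our knowledge, it has not been proved that threshold solutions are naked singularities, nor that smooth asymptotically flat data for \eqref{eq:E} can produce one.

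\subsection{Dispersion of global solutions}

\begin{thm}\label{T:dispersion}
There is an absolute constant $C_0$ with the following property. Let $h_0\in X$ satisfy \eqref{ell}, and assume $U>C_0\ell$. Then $U=\infty$,
\begin{equation}\label{decayV}
V(u)\leq C_0\,(\ell/u)^{1/4}\quad\text{for }u\geq C_0\ell,
\end{equation}
and $M(u)\to0$ as $u\to\infty$.
\end{thm}

\begin{rem}\label{R:complete}
If the central geodesic of the maximal development is future complete, then $U=\infty$ (see Subsection \ref{sub:end}). By \eqref{decayV}, every complete solution is thus a small solution in the sense of Theorem \ref{T:known}(i) from some cone onward. Blow-up at infinity does not occur.
\end{rem}

A first step in the proof is a universal bound on the mass ratio, in the spirit of Buchdahl's inequality for static stars \cite{Bu59}.

\begin{prop}\label{P:Buchdahl}
There is an absolute constant $c_0\in(0,\frac12)$ such that $\mu(u,r)\leq1-c_0$ whenever $u+r/4<U$. In particular, $\mu(u,r)\leq 1-c_0$ for all $r$ if $u+M<U$.
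\end{prop}

\subsection{The threshold of collapse}

\begin{definition}\label{D:naked}
A solution \emph{forms a naked singularity} if
\begin{itemize}
\item $U<\infty$ and $t(U)<\infty$;
\item $\partial_rh$ is bounded on $[0,U)\times[\eta,\infty)$ for every $\eta>0$;
\item $\mu/r\to\infty$ along a sequence of points tending to $(U,0)$.
\end{itemize}
\end{definition}

The sectional curvature of the planes tangent to the spheres of symmetry is $\mu/r^2$. The last condition therefore gives curvature blow-up at the center, and the maximal development is $\{u<U\}$. The first condition says that future null infinity is incomplete. Indeed, take an incoming radial null geodesic with affine parameter $s$, normalized by $dr/ds=-1$ on the initial cone. By the Raychaudhuri equation, $r$ is concave in $s$. The affine length is thus at most the total decrease of $r$, which is at most $t(U)/2$ however far out the geodesic starts.

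\begin{thm}\label{T:dichotomy}
Let $c\in(0,\frac12]$. There is $C_1=C_1(c)$ such that every solution with $\mu\leq1-c$ on $[0,U)\times[0,\infty)$ either is global, or forms a naked singularity with $t(U)\leq C_1\ell$.
\end{thm}

Let $\DD$ be the set of $h_0\in X$ such that $U=\infty$. By Theorem \ref{T:dispersion}, these are the data whose solutions disperse.

\begin{thm}\label{T:threshold}
The set $\DD$ is open in $X$. For every $h_0\in\partial\DD$, the solution forms a naked singularity. Moreover, it satisfies $\mu\leq1-c_0$ everywhere and $t(U)\leq C_1(c_0)\ell$.
\end{thm}

\subsection{Examples}

A solution whose development contains a trapped surface has $U<\infty$. By Theorem \ref{T:threshold}, every continuous path in $X$ from a dispersing solution to such a solution contains a naked singularity. The simplest paths are half-lines.

\begin{corol}\label{C:ray}
For every $h_0\in X\setminus\{0\}$ there is $\lambda_*\in(0,\infty)$ such that the solution with data $\lambda h_0$ disperses for $0\leq\lambda<\lambda_*$ and forms a naked singularity for $\lambda=\lambda_*$.
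\end{corol}

One can take $h_0=(r\phi_0)'$ for any nonzero $\phi_0\in C_c^\infty((0,\infty))$. The data are then smooth, flat near the vertex and vacuum for large $r$. There is no conflict with weak cosmic censorship, since $\partial\DD$ is nowhere dense.

\subsection{Comments on the proofs}

The strategy comes from the channels of energy method of Duyckaerts, Kenig and Merle \cite{DKM13,DKM14}, in the form given to it by Duyckaerts and Roy \cite{DuRo25} for systems. They show, working inward from $r=\infty$, that a solution which emits no radiation coincides with a stationary solution. They deduce that bounded solutions scatter when no nonzero stationary solution is regular.

Here the nontrivial stationary solutions are those of Schwarzschild and of Fisher and Janis--Newman--Winicour \cite{Fi48,JNW68}. None of them satisfies $0\leq\mu\leq1-c$ down to $r=0$. A mass confined to a ball must therefore be radiated. We prove this in a form that is uniform in the scale: once $\mu$ is small for $r\geq R$, it becomes small for $r\geq R/2$ after a time $O(R)$. The times spent at the scales $2^{-j}R$ have a finite sum, even after the gravitational redshift is taken into account. The field is thus weak at every scale after a finite Bondi time, unless a singularity has formed before.

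We have no bound on a critical norm and no profile decomposition. They are replaced by Proposition \ref{P:Buchdahl}, and by the fact that the incoming part of the field gains regularity as it travels inward. The proof of Proposition \ref{P:Buchdahl} adapts the mechanism of trapped surface formation of \cite{Ch91}. Obtaining singular solutions on the boundary of a basin of attraction is an old idea for parabolic equations \cite{NST84}.

\subsection{Outline of the paper}

Section \ref{S:prelim} collects the equations, the Cauchy theory and the regularity estimates along incoming rays. Section \ref{S:stationary} deals with stationary solutions and states the rigidity theorem, which is proved in Section \ref{S:rigidity}. In Section \ref{S:scale} we pass from one scale to the next. Proposition \ref{P:Buchdahl} is proved in Section \ref{S:ratio}, and the main theorems in Section \ref{S:all}. Section \ref{S:questions} lists some questions that remain open.

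Let us also mention that channels of energy were recently used by Jeong \cite{Je26} to prove soliton resolution for the corotational Skyrme model. In that model the quartic term prevents concentration at the origin. No such term is present in \eqref{eq:E}.

\section{Notations and preliminaries}\label{S:prelim}

\subsection{Notations}

We call \emph{cone} a half-line $\{u=\mathrm{const}\}$, and \emph{ray} an integral curve of $D$, that is, an incoming light ray $dr/du=-\bg/2$. Distinct rays do not meet. We set
\[
\partial_+=\partial_r,\qquad \partial_-=-\frac{2}{\bg}D ,
\]
which are the derivatives with respect to $r$ along cones and along rays. We also set
\[
\theta=r\partial_+\phi=h-\phi,\qquad \zeta=r\partial_-\phi,\qquad \omega=\partial_rh,\qquad b=\frac{\mu}{1-\mu}.
\]
The following identities are classical \cite{Ch86}:
\begin{gather}
r\partial_+\bg=b\bg,\qquad \partial_+(r\theta)=r\omega,\qquad \partial_+(\bg\zeta)=-\frac{\bg\theta}{r},\qquad r\partial_-\theta=-\zeta-b\theta,\label{basic}\\
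2\partial_+m=(1-\mu)\theta^2,\qquad 2\partial_-m=(1-\mu)\zeta^2 .\label{mass}
\end{gather}
By \eqref{mass}, $r\partial_+b=(1+b)(\theta^2-b)$ and $r\partial_-b=(1+b)(\zeta^2-b)$. Differentiating \eqref{eq:E} in $r$ gives
\begin{equation}\label{omega}
r\partial_-\omega=-2b\omega+\frac{\theta}{r}\big(3b-(1+b)\theta^2\big).
\end{equation}
Time dependence is measured by
\[
y=\theta-\zeta=\frac{2r}{\bg}\partial_u\phi,\qquad z=\omega+\frac{b\theta}{r}=\frac{2}{\bg}\partial_uh .
\]
From the preceding identities one computes
\begin{equation}\label{yz}
\partial_+(\bg y)=\bg z,\qquad r\partial_-z=-2bz+\big(b-(1+b)\theta(2\theta-y)\big)\frac{y}{r}.
\end{equation}

On each cone, $g$ and $\bg$ are nondecreasing, $1\leq\bg\leq g$, $\bg(u,\infty)=g(u,\infty)$, and
\begin{equation}\label{redshift}
\frac{\bg(u,r_2)}{\bg(u,r_1)}=\exp\int_{r_1}^{r_2}b\,\frac{dr}{r}.
\end{equation}
Since $\bg$ is bounded on compact time intervals, every ray can be followed backward to the initial cone. By \eqref{mass}, $m$ is nondecreasing outward along cones and backward along rays. In particular $0\leq m\leq M$.

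\subsection{Cauchy theory}

\begin{prop}\label{P:LWP}
For $h_0\in X$, equation \eqref{eq:E} has a unique maximal $C^1$ solution $h\in C([0,U),X)$. If $U<\infty$, then $\|h(u)\|_X$ is unbounded. If $h_0^n\to h_0$ in $X$ and $U'<U$, then for large $n$ the solution $h^n$ exists on $[0,U']$, and $h^n\to h$ in $C([0,U'],X)$.
\end{prop}

\begin{proof}
This is the iteration of \cite{Ch86}, with weaker weights. On a ball of $X$ we have, with constants depending on the ball,
\[
|\theta|\lesssim\min(r,r^{-a}),\qquad g\lesssim1,\qquad b\lesssim\min(r^2,r^{-1}).
\]
Write \eqref{eq:E} as $Dh=S$ and \eqref{omega} as $D\omega=\alpha\omega+\beta$, where
\[
\alpha=\frac{b\bg}{r}=\partial_r\bg,\qquad \beta=\frac{\bg\theta}{2r^2}\big((1+b)\theta^2-3b\big).
\]
Then $|\alpha|\lesssim\min(r,r^{-2})$, $|\beta|\lesssim\min(r,r^{-3-a})$ and $\partial_rS=\frac12\alpha\omega+\beta$. The quantities $\int|\theta|\,dr/r$, $\theta/r$ and $(g-\bg)/r$ are bounded. Hence $h\mapsto\bg$ and $h\mapsto S$ are Lipschitz on the ball for the sup norm.

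Define $h^{k+1}$ by solving $Dh^{k+1}=S$, with $\bg$ and $S$ computed from $h^k$. Rays move toward $r=0$, so no boundary condition is needed. On a time interval depending only on $\|h_0\|_X$, the iterates stay in a fixed ball of $X$ and contract in the sup norm. The same difference estimate gives uniqueness, and Lipschitz dependence on the data in the sup norm.

The limit $h$ is Lipschitz. Differentiating the integral equation along a ray with respect to its starting point shows that $D\omega=\alpha\omega+\beta$ along rays. The coefficients $\alpha,\beta$ do not involve $\omega$ and are continuous. They converge locally uniformly when $h$ converges uniformly within a ball of $X$. Solving this linear equation, and using the decay of $\alpha$ and $\beta$, we see that $h(u)$ is continuous in $X$ with respect to $u$ and $h_0$. The proposition follows by iterating in time.
\end{proof}

\subsection{Regularity along incoming rays}

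From here to the end of Section \ref{S:scale}, we fix $c\in(0,\frac12]$ and $U'<U$, and we assume
\begin{equation}\tag{A}\label{A}
\mu\leq1-c\quad\text{on }\QQ=[0,U']\times[0,\infty).
\end{equation}
Thus $b\leq\mu/c$. Unless otherwise stated, constants depend only on $c$.

\begin{lem}\label{L:interp}
Let $(u,r)\in\QQ$ with $r>0$. Let $\mu_*$ and $\omega_*$ be the maxima of $\mu(u,\rho)$ and $|\rho\,\omega(u,\rho)|$ for $r\leq\rho\leq2r$. Then, at $(u,r)$,
\begin{equation}\label{interp}
|\theta|^3+r^2|\partial_-\omega|\lesssim\mu_*^{3/2}+\mu_*\omega_* .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{mass}, $\int_r^{2r}\theta^2d\rho\lesssim r\mu_*$. Let $0<s\leq1$. We average $\rho\theta(\rho)$ over $[r,r+sr]$ and use $\partial_+(r\theta)=r\omega$. This gives
\[
|\theta(u,r)|\lesssim(\mu_*/s)^{1/2}+s\,\omega_* .
\]
If $\omega_*^2\leq\mu_*$ we take $s=1$. Otherwise we take $s=(\mu_*/\omega_*^2)^{1/3}$, or let $s\to0$ if $\mu_*=0$. This proves the bound on $\theta$. The bound on $\partial_-\omega$ follows from \eqref{omega} and $b|\theta|\lesssim\mu_*^{3/2}+|\theta|^3$.
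\end{proof}

The point of \eqref{interp} is that it is linear in $\omega_*$. We say that $\SSS\subset\QQ$ is \emph{saturated} if, starting from a point of $\SSS$, one stays in $\SSS$ when moving outward along a cone or backward along a ray.

\begin{lem}\label{L:Gronwall}
Let $\SSS$ be saturated. Let $\bar\mu$ be a continuous function such that $\mu(u,\rho')\leq\bar\mu(\rho)$ whenever $(u,\rho')\in\SSS$ and $\rho\leq\rho'\leq2\rho$. Let $W(r)$ be the supremum of $|\omega|$ over the points of $\SSS$ of radius at least $r$, with $W(\infty)=0$. Let $W_0(r)$ be the same supremum restricted to $u=0$. Then for $0<r<r_1\leq\infty$,
\[
W(r)\leq\Big(W(r_1)+W_0(r)+C\int_r^{r_1}\bar\mu^{3/2}\frac{d\rho}{\rho^2}\Big)\exp\Big(C\int_r^{r_1}\bar\mu\,\frac{d\rho}{\rho}\Big).
\]
\end{lem}

\begin{proof}
Follow a ray backward until it reaches the radius $r_1$ or the initial cone. By \eqref{interp}, for $r\leq s<r_1$,
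\[
W(s)\leq W(r_1)+W_0(r)+C\int_s^{r_1}\Big(\frac{\bar\mu^{3/2}}{\rho^2}+\frac{\bar\mu}{\rho}W\Big)d\rho .
\]
Since $h\in C([0,U'],X)$, the function $W$ is bounded. We conclude by Gronwall's lemma.
\end{proof}

\begin{corol}\label{C:continuation}
Assume $\mu\leq1-c$ on $[0,U)\times[0,\infty)$. Then
\begin{equation}\label{far}
|\omega(u,r)|\lesssim\ell^ar^{-1-a}\quad\text{for }0\leq u<U,\ r\geq\ell,
\end{equation}
and $\omega$ is bounded on $[0,U)\times[\eta,\infty)$ for every $\eta>0$. If in addition $\mu/r$ is bounded, then $U=\infty$.
\end{corol}

\begin{proof}
Apply Lemma \ref{L:Gronwall} with $\SSS=\QQ$, $r_1=\infty$ and $\bar\mu=\min(1,2\ell/\rho)$. The resulting bounds do not depend on $U'$, and give the first two statements. If $\mu\leq Br$, we can take $\bar\mu=\min(2B\rho,2\ell/\rho)$. Both integrals then converge down to $r=0$, so $\|h(u)\|_X$ is bounded. By Proposition \ref{P:LWP}, $U=\infty$.
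\end{proof}

\section{Stationary solutions}\label{S:stationary}

\subsection{Almost stationary cones}

A solution is stationary when $z=0$. On each cone it then satisfies
\[
r\partial_r\theta=-(1+b)\theta,\qquad r\partial_r\mu=-\mu+(1-\mu)\theta^2 .
\]
The solutions with $\theta=0$ are the Schwarzschild metrics, and the others are those of \cite{Fi48,JNW68}. We do not need their explicit form. The next lemma shows that none of them, except flat space, is compatible with \eqref{A} and $m\geq0$. It also shows that this fact is stable.

\begin{lem}\label{L:static}
On every cone of $\QQ$, for $0<2\eta\leq A$,
\[
m(u,A)\lesssim\eta+A\Big(\int_\eta^A|z(u,r)|\,dr\Big)^2 .
\]
\end{lem}

\begin{proof}
By \eqref{mass}, $\int_\eta^{2\eta}\theta^2dr\leq2\eta/c$. Hence $\theta(u,\eta')^2\leq2/c$ for some $\eta'\in[\eta,2\eta]$. Since $\partial_+(r\theta)=rz-b\theta$ and $b\geq0$, we have $\partial_+|r\theta|\leq r|z|$. Thus
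\[
|\theta(u,r)|\lesssim\frac\eta r+\int_\eta^A|z|\,d\rho\quad\text{for }\eta'\leq r\leq A .
\]
It remains to use $m(u,A)\leq\frac12\eta'+\frac12\int_{\eta'}^A\theta^2dr$.
\end{proof}

\subsection{Rigidity theorem}

By \eqref{mass}, the drop of $m$ along a ray is the outgoing energy that crosses it. If this drop is small on a long and distant piece of a ray, the solution is almost stationary inside.

\begin{thm}\label{T:rigidity}
Let $0<\eta\leq1\leq B$. There is $C=C(c,\eta,B)$ with the following property. Let $K\geq C$, and let $\Gamma=\{r=r_\Gamma(u)\}$ be a piece of ray in $\QQ$ going from $(u_1,2K)$ to $(u_2,K)$. Assume that
\begin{equation}\label{hyprig}
|\theta|\leq Br^{-3/4},\qquad b\leq Br^{-1},\qquad |z|\leq Br^{-7/4}
\end{equation}
for $u_1\leq u\leq u_2$ and $\eta\leq r\leq r_\Gamma(u)$. Let $\eps=m(u_1,2K)-m(u_2,K)$. Then
\[
\int_\eta^K|z(u_2,r)|\,dr\leq C\big(\eps^{1/2}+K^{-1/4}\big).
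\]
\end{thm}

\section{Proof of the rigidity theorem}\label{S:rigidity}

In this section, constants depend on $c$, $\eta$ and $B$.

\smallskip
\noindent\emph{Step 1. The time derivative on $\Gamma$.}
Let $y_\Gamma(u)=y(u,r_\Gamma(u))$. By \eqref{mass}, $\int_\Gamma\zeta^2dr\leq2\eps/c$. By \eqref{hyprig}, $\int_\Gamma\theta^2dr\lesssim K^{-1/2}$, and also $\eps\leq B/2$. Therefore
\begin{equation}\label{delta}
\delta^2:=\int_\Gamma y_\Gamma^2\,dr\lesssim\eps+K^{-1/2}\lesssim1 .
\end{equation}
Let $\Lambda=e^{B/\eta}$. By \eqref{redshift} and \eqref{hyprig},
\begin{equation}\label{Lambda}
1\leq\frac{\bg(u,r_\Gamma(u))}{\bg(u,r)}\leq\Lambda\quad\text{for }u_1\leq u\leq u_2,\ \eta\leq r\leq r_\Gamma(u).
\end{equation}
The first equation in \eqref{yz} then gives, at the same points,
\begin{equation}\label{ybound}
|y(u,r)|\leq\Lambda\Big(|y_\Gamma(u)|+\int_r^{r_\Gamma(u)}|z(u,\rho)|\,d\rho\Big).
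\end{equation}

\smallskip
\noindent\emph{Step 2. A region determined from outside.}
Let $\rho_*=K/\Lambda$. We may assume $\rho_*\geq1$. Define
\[
\Omega=\big\{(u,r):\ u_1\leq u\leq u_2,\ \ \eta\leq r\leq\rho_*,\ \ r_\Gamma(u)\leq K+\Lambda(r-\eta)\big\}.
\]
This set contains $\{u_2\}\times[\eta,\rho_*]$. If $(u,r)\in\Omega$, then $(u,\rho)\in\Omega$ for $r\leq\rho\leq\rho_*$.

Consider a ray inside $\Gamma$, parametrized by its radius $\rho\geq\eta$. By \eqref{Lambda},
\begin{equation}\label{speed}
1\leq\frac{dr_\Gamma}{d\rho}\leq\Lambda
\end{equation}
along it. Since $K+\Lambda(\rho_*-\eta)<2K$, the backward ray from a point of $\Omega$ stays in $\Omega$ until it reaches the radius $\rho_*$.

For $\eta\leq r\leq\rho_*$, let
\[
Z(r)=\max\{|z(u,r)|:(u,r)\in\Omega\},\qquad F(r)=\rho_*^{-3/4}+\int_r^{\rho_*}Z\,d\rho .
\]
By \eqref{hyprig}, $F\lesssim1$. By \eqref{ybound} and \eqref{hyprig}, $|y|\lesssim|y_\Gamma|+F$ on $\Omega$.

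\smallskip
\noindent\emph{Step 3. Integration inward.}
By \eqref{yz}, \eqref{hyprig} and Step 2, on $\Omega$ we have
\[
\Big|\partial_-z+\frac{2b}{r}z\Big|\lesssim r^{-11/4}\big(|y|+y^2\big)\lesssim r^{-11/4}\big(|y_\Gamma|+y_\Gamma^2+F(r)\big).
\]
We integrate along the backward ray up to the radius $\rho_*$. The integrating factor is at most $\Lambda^2$. By \eqref{speed}, $\int y_\Gamma^2\,d\rho\leq\delta^2$ along this ray. With the Cauchy--Schwarz inequality and $\delta\lesssim1$, we obtain
\[
Z(r)\lesssim\rho_*^{-7/4}+\delta\,r^{-9/4}+\int_r^{\rho_*}\rho^{-11/4}F(\rho)\,d\rho .
\]
One more integration gives
\[
F(r)\lesssim\rho_*^{-3/4}+\delta+\int_r^{\rho_*}\rho^{-7/4}F(\rho)\,d\rho .
\]
By Gronwall's lemma, $F(\eta)\lesssim K^{-3/4}+\delta$. Finally $\int_{\rho_*}^K|z(u_2,r)|\,dr\lesssim\rho_*^{-3/4}$ by \eqref{hyprig}. The theorem follows from \eqref{delta}. \qed

\section{From one scale to the next}\label{S:scale}

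\subsection{Exterior regions}

At the scale $R>0$ we measure time by
\[
\tau_R(u)=\int_0^u\bg(u',R)\,du' .
\]
Let $P=(u,r)\in\QQ$ with $r\geq R$. We denote by $\hat u(P)$ the time at which the ray through $P$ reaches the radius $R$, with $\hat u(P)=U'$ if this does not happen in $\QQ$. In $\{r\geq R\}$, rays satisfy $dr/d\tau_R\leq-\frac12$. Hence
\begin{equation}\label{label}
\tau_R(u)\leq\tau_R(\hat u(P))\leq\tau_R(u)+2r .
\end{equation}
For $u_0\in[0,U']$, we set
\[
\EE(u_0,R)=\{P\in\QQ:\ r\geq R,\ \hat u(P)\geq u_0\},\qquad T(P)=\tau_R(\hat u(P))-\tau_R(u_0).
\]
The set $\EE(u_0,R)$ is saturated and contains $[u_0,U']\times[R,\infty)$. The function $T$ is constant along rays and nondecreasing along cones.

Let $\sigma\in(0,\frac18]$ be a constant depending only on $c$, to be fixed in the next proof. We consider the property
\[
\mathcal H(u_0,R):\qquad \mu\leq\sigma\ \text{ on }\EE(u_0,R),\qquad |r\omega|\leq\sigma\ \text{ on }\EE(u_0,R)\cap\{u=0\}.
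\]

\begin{prop}\label{P:exterior}
If $\sigma$ is small enough, $\mathcal H(u_0,R)$ implies
\[
|r\omega|+|\theta|+\mu\lesssim\Big(\frac Rr\Big)^{3/4}+\Big(\frac{r}{r+T}\Big)^{1/2}\quad\text{on }\EE(u_0,R).
\]
\end{prop}

\begin{proof}
By scaling we take $R=1$. We write $\EE=\EE(u_0,1)$, and $w$ for the right-hand side. In this proof, constants do not depend on $\sigma$.

Let $P=(u,r)\in\EE$. The backward ray from $P$ meets the initial cone at a radius $r_0\geq r$. By \eqref{label}, $2r_0\geq T(P)$, so that $3r_0\geq r+T(P)$. Integrating \eqref{interp} along this ray gives
\begin{equation}\label{ray}
|r\omega(P)|\leq\frac{3\sigma r}{r+T(P)}+Cr\int_r^{r_0}\big(\mu_*^{3/2}+\mu_*\omega_*\big)\frac{d\rho}{\rho^2}.
\end{equation}

\noindent\emph{Step 1. Smallness.}
The quantity $N_0=\sup_\EE|r\omega|$ is finite. By \eqref{ray}, $N_0\leq3\sigma+C\sigma^{3/2}+C\sigma N_0$. Thus $N_0\lesssim\sigma$ if $\sigma$ is small. By \eqref{interp}, $|\theta|\lesssim\sigma^{1/2}$ on $\EE$.

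\smallskip
\noindent\emph{Step 2. Integration along cones.}
Let $N=\sup_\EE|r\omega|/w$. It is finite, since $T$ is bounded on $\QQ$. We claim that on $\EE$,
\begin{equation}\label{cone}
|\theta|\lesssim(\sigma^{1/2}+N)\,w,\qquad \mu\lesssim\sigma^{1/2}(\sigma^{1/2}+N)\,w .
\end{equation}
If $T(P)\leq4r$, then $w(P)\gtrsim1$, and \eqref{cone} follows from Step 1.

Assume $T(P)>4r$. By \eqref{label}, the points $(u,\rho)$ with $1\leq\rho\leq r$ belong to $\EE$ and satisfy $T\geq T(P)/2$. Therefore $\frac1r\int_1^rw(u,\rho)\,d\rho\lesssim w(P)$. The claim now follows from Step 1 and
\[
\theta(u,r)=\frac{\theta(u,1)}r+\frac1r\int_1^r\rho\,\omega\,d\rho,\qquad \mu(u,r)\leq\frac\sigma r+\frac1r\int_1^r\theta^2d\rho .
\]

\noindent\emph{Step 3. Conclusion.}
Take the point of radius $\rho$ on the backward ray from $P$. The points of the same cone with radius in $[\rho,2\rho]$ satisfy $T\geq T(P)$, hence $w\leq(2\rho/r)^{1/2}w(P)$. By \eqref{cone} and $\mu\leq\sigma$,
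\[
\mu_*^{3/2}+\mu_*\omega_*\lesssim\sigma(\sigma^{1/2}+N)(\rho/r)^{1/2}w(P).
\]
Inserting this in \eqref{ray}, we get $N\lesssim\sigma+\sigma N$. Thus $N\lesssim\sigma$ for $\sigma$ small, and we conclude by \eqref{cone}.
\end{proof}

From now on $\sigma$ is fixed. Inside the radius $R$ we lose smallness, but we keep a bound.

\begin{lem}\label{L:interior}
Assume $\mathcal H(u_0,1)$, and let $0<\eta<1$. Then $|\omega|+|\theta|\leq C(c,\eta)$ at every $(u,r)\in\QQ$ such that $\eta\leq r\leq1$ and $\tau_1(u)-\tau_1(u_0)\geq2\eta^{-1/c}$.
\end{lem}

\begin{proof}
Let $\SSS$ be the union of $\EE(u_0,1)$ and of the points with $0<r<1$ whose backward ray reaches the radius $1$ at a time at least $u_0$. This set is saturated. By \eqref{redshift} and $b\leq1/c$, rays satisfy
\begin{equation}\label{strip}
\frac{dr}{d\tau_1}\leq-\frac12\eta^{1/c}\quad\text{for }\eta\leq r\leq1 .
\end{equation}
So the points in the statement belong to $\SSS$. In the notation of Lemma \ref{L:Gronwall}, $W_0\leq\sigma$, and $W(1)\lesssim1$ by Proposition \ref{P:exterior}. That lemma, with $r_1=1$ and $\bar\mu=1$, bounds $\omega$. Then \eqref{interp} bounds $\theta$.
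\end{proof}

\subsection{Evacuation of the mass}

\begin{prop}\label{P:step}
There is $T_*=T_*(c)$ with the following property. If $\mathcal H(u_0,R)$ holds, and $u_0'\leq U'$ satisfies $\tau_R(u_0')=\tau_R(u_0)+T_*R$, then $\mathcal H(u_0',R/2)$ holds.
\end{prop}

\begin{proof}
By scaling we take $R=1$, and we write $\tau=\tau_1$. We will choose $\eta\in(0,\frac12)$, then a large $K_0\geq\eta^{-2}$ and a large integer $n$, all depending only on $c$. Let
\[
K_1=2^nK_0,\qquad T_1=K_1^{5/2}+2K_1+2\eta^{-1/c}.
\]
The main point is to prove that, for $u\leq U'$,
\begin{equation}\label{evac}
\tau(u)-\tau(u_0)\geq T_1\quad\Longrightarrow\quad m(u,1)\leq\sigma/4 .
\end{equation}

\noindent\emph{Step 1. Bounds inside the backward ray.}
Let $u$ be as in \eqref{evac}, and let $\Gamma$ be the backward ray from $(u,1)$. By \eqref{label}, it meets the initial cone at a radius at least $T_1/2\geq K_1$.

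Let $u'\leq u$ be a time with $r_\Gamma(u')\leq K_1$. By \eqref{label} again,
\[
\tau(u')-\tau(u_0)\geq K_1^{5/2}+2\eta^{-1/c}.
\]
On the cone $u'$, for $1\leq r\leq K_1$, we thus have $(r/T)^{1/2}\leq r^{-3/4}$. Proposition \ref{P:exterior} gives
\begin{equation}\label{near}
|\theta|+|r\omega|\lesssim r^{-3/4},\qquad m\leq\frac\sigma2+\frac12\int_1^r\theta^2d\rho\lesssim1 ,
\end{equation}
with constants depending only on $c$. It follows that $b\lesssim r^{-1}$ and $|z|\lesssim r^{-7/4}$ there. Together with Lemma \ref{L:interior}, this shows that \eqref{hyprig} holds on these cones for $\eta\leq r\leq K_1$, with $B=B(c,\eta)$.

\smallskip
\noindent\emph{Step 2. A quiet piece of the ray.}
The mass is monotone along $\Gamma$, and it is bounded between the radii $K_0$ and $K_1$ by \eqref{near}. Hence there is $K=2^iK_0$, $0\leq i<n$, such that the mass drops by at most $C/n$ between the points $(u_1,2K)$ and $(u_2,K)$ of $\Gamma$. By Theorem \ref{T:rigidity},
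\[
F:=\int_\eta^K|z(u_2,r)|\,dr\leq C(c,\eta)\big(n^{-1/2}+K_0^{-1/4}\big).
\]
We use Lemma \ref{L:static} with $A=\eta^{-2}$, and \eqref{near} for $r\geq\eta^{-2}$. This yields
\[
m(u,1)\leq m(u_2,K)\leq m(u_2,\eta^{-2})+\frac12\int_{\eta^{-2}}^K\theta^2dr\leq C(c)\big(\eta+\eta^{-2}F^2\big).
\]
Choosing $\eta$ small, and then $K_0$ and $n$ large, we obtain \eqref{evac}.

\smallskip
\noindent\emph{Step 3. Conclusion.}
Let $T_*=T_1+2^{1/c}$ and $P\in\EE(u_0',\frac12)$. By \eqref{strip}, a ray crosses the strip $\frac12\leq r\leq1$ in a $\tau$-time at most $2^{1/c}$. The ray through $P$ does not reach the radius $\frac12$ before $u_0'$. It therefore stays in $\{r\geq1\}$ as long as $\tau\leq\tau(u_0)+T_1$.

In particular, its part in $\{r\geq1\}$ lies in $\EE(u_0,1)$, and this part includes its starting point on the initial cone. This gives the second half of $\mathcal H(u_0',\frac12)$, and the first half when $r(P)\geq1$. If $\frac12\leq r(P)<1$, the ray has crossed the radius $1$ at a time $u$ to which \eqref{evac} applies. Then $\mu(P)\leq4m(u,1)\leq\sigma$.
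\end{proof}

\section{Boundedness of the mass ratio}\label{S:ratio}

In this section we prove Proposition \ref{P:Buchdahl}. We do not assume \eqref{A}. The idea is that a sphere with $\mu$ close to $1$ becomes trapped almost at once, unless an intense outgoing flux crosses it, and that no such flux is available.

\smallskip
\noindent\emph{Step 1. A bound on each dyadic shell.}
On any cone and for any $R>0$, the Cauchy--Schwarz inequality and \eqref{mass} give
\begin{equation}\label{dyadic}
\Big(\int_{R/2}^R\bg|\theta|\frac{dr}{r}\Big)^2\leq\int_{R/2}^R\frac{\bg}{g}\theta^2dr\int_{R/2}^R\frac{\bg g}{r^2}\,dr\leq2m(R)\,\frac{4\bg(R)^2}{R}\leq4\bg(R)^2 .
\end{equation}

\noindent\emph{Step 2. The outgoing flux.}
Fix $s\in(0,\frac18]$ so small that $8s+8sL^2\leq\frac12$, where $L=1+\log_2(1/s)$. By scaling, it suffices to bound $\mu(u_1,1)$ when $u_1+\frac14<U$.

Let $\Gamma$ be the ray from $(u_1,1)$, followed up to the time $u_2$ at which its radius is $1-s$. Since $\bg\geq1$, we have $u_2\leq u_1+2s<U$. Let $\Gamma_0$ be the ray from $(u_1,2s)$, on the same time interval. It moves no faster than $\Gamma$, so its radius $r_0(u)$ stays in $[s,2s]$. In particular $r_\Gamma\geq2r_0$. An index $0$ or $\Gamma$ indicates a value on the corresponding ray.

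By the third identity in \eqref{basic}, and \eqref{dyadic} on at most $L$ shells,
\[
|\zeta_\Gamma|\leq\frac{\bg_0}{\bg_\Gamma}|\zeta_0|+2L .
\]
Moreover $\bg_\Gamma\geq\bg(u,2r_0)\geq g_0/2$, so that $\bg_0/\bg_\Gamma\leq2(1-\mu_0)$. Along rays $|dr|=\frac12\bg\,du$. Using \eqref{mass}, we deduce
\begin{align*}
\int_\Gamma\zeta^2dr&\leq2\int_{\Gamma_0}\frac{\bg_0}{\bg_\Gamma}\zeta^2dr+8sL^2\leq4\int_{\Gamma_0}(1-\mu)\zeta^2dr+8sL^2\\
&\leq8m(u_1,2s)+8sL^2\leq\tfrac12 .
\end{align*}

\noindent\emph{Step 3. Conclusion.}
Along $\Gamma$, let $x=1-\mu$, $\xi=\log(1/r)$ and $I(\xi)=\int_0^\xi\zeta^2d\xi'$. By Step 2, $I\leq1$. By \eqref{mass},
\[
\frac{dx}{d\xi}=-1+(1+\zeta^2)x,\qquad\text{that is,}\qquad\frac{d}{d\xi}\big(xe^{-\xi-I}\big)=-e^{-\xi-I}.
\]
Since $x>0$ at the end of $\Gamma$, we get $1-\mu(u_1,1)\geq s/e$. This is the first statement, with $c_0=s/e$. The second follows, since $\mu\leq\frac12$ for $r>4M$. \qed

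\section{Decay at all scales}\label{S:all}

\subsection{Summation over the scales}

\begin{prop}\label{P:allscales}
Let $c\in(0,\frac12]$. There is $C_1=C_1(c)$ with the following property. Assume \eqref{ell}, \eqref{A} and $t(U')>C_1\ell$. Then there is $u_*<U'$, independent of $U'$, with $u_*\leq C_1\ell$ and such that for $u_*<u\leq U'$ and all $r>0$,
\begin{equation}\label{final}
\mu\leq\sigma,\qquad |r\omega|+|\theta|\lesssim\Big(\frac{r}{u-u_*}\Big)^{1/2},\qquad\mu\lesssim\frac{r}{u-u_*}.
\end{equation}
\end{prop}

\begin{proof}
Let $R_0=2\ell/\sigma$ and $R_j=2^{-j}R_0$. As long as they exist in $[0,U']$, define the times $u_j$ by
\[
\tau_{R_0}(u_0)=\frac{2\ell}{\sigma^2},\qquad\tau_{R_j}(u_{j+1})=\tau_{R_j}(u_j)+T_*R_j .
\]

\noindent\emph{Step 1. Induction.}
For $r\geq R_0$ we have $\mu\leq2M/r\leq\sigma R_0/r$. By \eqref{label}, a point $(0,r)$ of $\EE(u_0,R_0)$ has $r\geq\ell/\sigma^2$. At such a point $|r\omega|\leq(\ell/r)^{1/2}\leq\sigma$ by \eqref{ell}. Thus $\mathcal H(u_0,R_0)$ holds. By Proposition \ref{P:step}, $\mathcal H(u_j,R_j)$ holds whenever $u_j$ exists.

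\smallskip
\noindent\emph{Step 2. The Bondi time.}
On every cone, $b\leq2\sigma R_0/r$ for $r\geq R_0$. On a cone $u\geq u_j$, we also have $b\leq2\sigma$ for $r\geq R_j$. By \eqref{redshift},
\[
g(u,\infty)\leq e^{2\sigma}\bg(u,R_0)\ \text{ for all }u,\qquad g(u,\infty)\leq e^{2\sigma}2^{2\sigma j}\bg(u,R_j)\ \text{ for }u\geq u_j .
\]
Hence $t(u_0)\leq 2e^{2\sigma}\ell/\sigma^2$. The Bondi time elapsed between $u_j$ and $u_{j+1}$, or between $u_j$ and $U'$ if $u_{j+1}$ does not exist, is at most $e^{2\sigma}2^{-(1-2\sigma)j}T_*R_0$.

Since $\sigma\leq\frac18$, the sum of all these bounds is of the form $C_1(c)\ell$. As $t(U')>C_1\ell$, all the $u_j$ exist. Their limit $u_*$ satisfies $u_*\leq t(u_*)\leq C_1\ell$, and $u_*<U'$.

\smallskip
\noindent\emph{Step 3. The estimates.}
Let $u>u_*$ and $r>0$. For large $j$, the point $(u,r)$ belongs to $\EE(u_j,R_j)$, so $\mu\leq\sigma$ there. It also satisfies $T\geq\tau_{R_j}(u)-\tau_{R_j}(u_j)\geq u-u_*$. Letting $j\to\infty$ in Proposition \ref{P:exterior}, we get the second bound in \eqref{final}. The third follows from $\mu\leq\frac1r\int_0^r\theta^2d\rho$.
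\end{proof}

\subsection{End of the proofs}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{T:dichotomy}]
Assume $U<\infty$. By Corollary \ref{C:continuation}, $\omega$ is bounded away from the center, and $\mu/r$ is unbounded. Now $\mu/r$ is bounded on $\{r\geq\eta\}$ for every $\eta>0$, and on $\{u\leq U'\}$ for every $U'<U$. So it blows up along a sequence tending to $(U,0)$.

If we had $t(U)>C_1\ell$, Proposition \ref{P:allscales} would apply for all $U'$ close to $U$. By \eqref{final}, $\mu/r$ would be bounded for $u$ close to $U$, a contradiction. Thus $t(U)\leq C_1\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dispersion}]
We take $c=c_0/2$, so that all constants are absolute. Let $C_0\geq2C_1+2$.

\smallskip
\noindent\emph{Step 1. Global existence.}
Let $U''$ be the supremum of the $U'<U$ for which \eqref{A} holds. By Proposition \ref{P:Buchdahl}, $U''\geq U-M>C_1\ell$. The function $u\mapsto\sup_r\mu(u,r)$ is continuous. If $U''<U$, then \eqref{A} holds with $U'=U''$, and \eqref{final} gives $\mu(U'',\cdot)\leq\sigma<1-c$. This contradicts the definition of $U''$.

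Thus $\mu\leq1-c$ on $[0,U)\times[0,\infty)$. Since $t(U)\geq U>C_1\ell$, Theorem \ref{T:dichotomy} gives $U=\infty$.

\smallskip
\noindent\emph{Step 2. Decay.}
Let $u\geq C_0\ell$, so that $u-u_*\geq u/2$. Let $A\geq\ell$. We use \eqref{final} for $r\leq A$ and \eqref{far} for $r\geq A$, and obtain
\[
V(u)\lesssim(A/u)^{1/2}+(\ell/A)^{1/2}.
\]
Taking $A=(\ell u)^{1/2}$ and increasing $C_0$, we get \eqref{decayV}.

For $r\geq A$, the identity $\partial_+(r\theta)=r\omega$ gives $|\theta|\lesssim_a\frac Ar(A/u)^{1/2}+(\ell/r)^a$. Therefore
\[
M(u)\leq m(u,A)+\frac12\int_A^\infty\theta^2dr\lesssim_a\frac{A^2}{u}+\ell^{2a}A^{1-2a}.
\]
Letting $u\to\infty$, and then $A\to\infty$, we see that $M(u)\to0$.
\end{proof}

\begin{proof}[Proof of Remark \ref{R:complete}]
Assume that the central geodesic of the maximal $C^1$ development is complete. By the Raychaudhuri equation, its past contains no trapped or marginally trapped sphere. The ray that reaches the center at time $v$ meets the cone $u$ at a radius at least $(v-u)/2$. So the coordinates $(u,r)$ cover $[0,\infty)^2$, and $h$ is a $C^1$ solution there.

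The argument of Section \ref{S:ratio} is local, and gives $\mu\leq1-c_0$. If $U$ were finite, $\mu/r$ would be bounded on $[0,U]\times[0,\infty)$, because $h$ is $C^1$ up to the center. This contradicts Corollary \ref{C:continuation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:threshold}]
Let $h_0\in\DD$, and choose $\ell$ such that \eqref{ell} holds in a neighborhood of $h_0$. By Proposition \ref{P:LWP}, all data close enough to $h_0$ have $U>C_0\ell$. They belong to $\DD$ by Theorem \ref{T:dispersion}. Thus $\DD$ is open.

Let $h_0\in\partial\DD$. Then $h_0\notin\DD$, that is, $U<\infty$. Take $h_0^n\in\DD$ converging to $h_0$. By Proposition \ref{P:Buchdahl}, the corresponding solutions satisfy $\mu\leq1-c_0$ everywhere. By Proposition \ref{P:LWP}, this bound passes to the limit on $[0,U)\times[0,\infty)$. We conclude by Theorem \ref{T:dichotomy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:ray}]
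Let $\theta_0$ be the function $\theta$ associated with $h_0$. Since $h_0\neq0$ and $h_0(\infty)=0$, there is $r>0$ with $\theta_0(r)\neq0$. For the data $\lambda h_0$,
\[
1-\mu(0,r)=\frac1r\int_0^r\exp\Big(-\lambda^2\int_\rho^r\theta_0^2(s)\frac{ds}{s}\Big)d\rho\longrightarrow0\quad\text{as }\lambda\to\infty .
\]
By Proposition \ref{P:Buchdahl}, $\lambda h_0\notin\DD$ for large $\lambda$. On the other hand, $\DD$ is open and contains $0$. Hence $\lambda_*=\inf\{\lambda>0:\lambda h_0\notin\DD\}$ is positive and finite, and $\lambda_*h_0\in\partial\DD$. We conclude by Theorem \ref{T:threshold}.
\end{proof}

\section{Further questions}\label{S:questions}

Theorem \ref{T:threshold} gives the causal nature of the threshold singularity, but not its profile. We do not prove that it is asymptotically self-similar, nor that the profile is the universal one observed in \cite{Chop93}. We also do not prove that $\partial\DD$ is a hypersurface, or that each of its points is a limit in $X$ of data forming a black hole. The instability theorem of \cite{Ch99} uses perturbations that are rougher than those allowed here.

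The proofs use the absence of regular stationary solutions, through Lemma \ref{L:static}, and the bound of Proposition \ref{P:Buchdahl}. Either can fail for other matter models, and the threshold may then be of a different kind. For charged Vlasov matter, for instance, it can contain extremal black holes \cite{KU24}.

\end{document}
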